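\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{intro-theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ascr}{\mathscr{A}}
\newcommand{\Nscr}{\mathscr{N}}
\newcommand{\Uscr}{\mathscr{U}}
\newcommand{\Vscr}{\mathscr{V}}
\newcommand{\Xscr}{\mathscr{X}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\ufr}{\mathfrak{u}}
\newcommand{\vfr}{\mathfrak{v}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
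\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Arithmetic monodromy for large subvarieties\\ of the Siegel moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\scshape Abstract.\ } We show that for large $g$ every Hodge generic subvariety of the complex moduli space $\Ascr_g$ of dimension at least $\frac12\dim\Ascr_g$ has monodromy group of finite index in $\Sp_{2g}(\ZZ)$. Nothing is assumed about its equations, its singularities or its degenerations. We also prove a version for arbitrary subvarieties, with a dimension bound that is optimal for even $g$. The proof uses a complex analogue of a Bruhat stratum to produce degenerations, and then an induction over the boundary.

\section*{Introduction}

\subsection*{Background}

Let $\Ascr_g$ be the moduli space of principally polarized abelian varieties of dimension $g$. In characteristic $p$, Wedhorn \cite{Wd} stratifies $\Ascr_g$, and every Shimura variety of PEL type with good reduction, by the position of the Hodge filtration relative to a horizontal subbundle, the conjugate filtration. He proves that these Bruhat strata have the codimension predicted by group theory. Once the local structure of a subvariety of $\Ascr_g$ is known, the basic global question is how large its monodromy is. For Hecke invariant strata, results on $\ell$-adic monodromy underlie the irreducibility theorems of Chai and Oort \cite{CO}.

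Here we take up this question over $\CC$, for subvarieties with no special structure. It then has a finer form, because the monodromy group is a subgroup of the discrete group $\Sp_{2g}(\ZZ)$. A Zariski dense subgroup can have infinite index, in which case it is called \emph{thin}. The $\ell$-adic monodromy does not detect this. Griffiths and Schmid \cite{GS} asked whether monodromy groups are always arithmetic. Deligne and Mostow \cite{DM} and Nori \cite{No} found families for which they are not, and deciding which case occurs is a well-known problem (see \cite{Sar}).

The positive results known to us are of two kinds. Some concern particular families whose vanishing cycles can be computed, as in \cite{AC}, \cite{SV}, \cite{Ve2}. The others are Lefschetz theorems, which need a positivity assumption on the equations or on the normal bundle (\cite{GM}, \cite{NR}). We show that a large dimension is enough.

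\subsection*{Main results}

Let $X\to S$ be a polarized abelian scheme of relative dimension $g$ over a normal connected complex variety. Its \emph{number of moduli} $\nu(X)$ is the dimension of the image of $S$ in the moduli space. We call $X$ \emph{Hodge generic} if a very general fiber has Mumford--Tate group $\GSp_{2g}$. Our main result is the following (Theorem~\ref{Main}).

\begin{intro-theorem}\label{Intro1}
There is an integer $g_0$ with the following property. If $g\ge g_0$, if $X$ is Hodge generic, and if
\[
\nu(X)>\frac{g^2+3}{4},
\]
then the monodromy group of $X$ is an arithmetic subgroup of $\Sp_{2g}(\QQ)$.
\end{intro-theorem}

As $\dim\Ascr_g=g(g+1)/2$, this applies to the normalization of every irreducible Hodge generic $V\subseteq\Ascr_g$ with $\dim V\ge\frac12\dim\Ascr_g$. Geometrically it says that the inverse image of $V$ in the Siegel upper half space has only finitely many irreducible components. A bound which is weaker for large $g$, but holds for all $g\ge4$, is given in Corollary~\ref{AllGenera}.

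Without genericity we obtain the following (Corollary~\ref{General}).

\begin{intro-theorem}\label{Intro2}
Let $g\ge 2g_0$ and $\nu(X)>g(g+2)/4$. After a finite \'etale base change, $X$ is isogenous to a product $X_1\times X'$, where $X_1$ has relative dimension $h>g/2$, and the monodromy group of $X$ is commensurable with the product of $\Sp_{2h}(\ZZ)$ and the monodromy group of $X'$.
\end{intro-theorem}

For even $g$ the bound $g(g+2)/4$ cannot be lowered (Example~\ref{Sharp}). We do not know the best bound in Theorem~\ref{Intro1}, and we have not tried to find a small value of $g_0$.

The proof has three steps. The first replaces the conjugate filtration of \cite{Wd} by a flat isotropic subspace. The Ax--Schanuel theorem \cite{MPT} shows that the corresponding closed Bruhat stratum has the expected codimension, and this yields subfamilies with a large isogeny factor that varies freely. We learned this use of Ax--Schanuel from the work of Grushevsky, Mondello, Salvati Manni and Tsimerman on compact subvarieties \cite{GMST}; see also \cite{ES}, \cite{KU}.

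In the second step we let that factor degenerate. Passing to the boundary in order to lower $g$ is familiar from Oort's study of the Ekedahl--Oort strata \cite{Oo}. Either the extension data of the limit can move in a certain direction while its abelian part stays fixed, or the abelian part retains many moduli. In the third step we show that the first case produces enough unipotent elements of small rank to reach the arithmeticity criterion of Venkataramana \cite{Ve1}. The second case feeds an induction on $g$.

\subsection*{Contents of the paper}

Section~\ref{FAM} fixes notation and collects facts about monodromy groups. Decomposable subfamilies are constructed in Section~\ref{BRUHAT}, and monodromy near the boundary is studied in Section~\ref{BOUNDARY}. Section~\ref{PROOF} contains the proofs of Theorems~\ref{Intro1} and~\ref{Intro2}. They rely on a lemma about Zariski dense subgroups, which is proved in Section~\ref{UNIP}.

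\section{Families of abelian varieties and their monodromy}\label{FAM}

We set $d_h:=h(h+1)/2$. Then $d_{a+b}=d_a+ab+d_b$.

\subsection*{Group theoretical notation}

Let $(H,\langle\ ,\ \rangle)$ be a symplectic $\QQ$-vector space. For $x,y\in H$ we define $x\cdot y\in\Lie\Sp(H)$ by
\[
(x\cdot y)(v):=\langle x,v\rangle y+\langle y,v\rangle x.
\]
For all $A\in\Lie\Sp(H)$ one has
\begin{equation}\label{Bracket}
[A,x\cdot y]=(Ax)\cdot y+x\cdot(Ay).
\end{equation}

Let $\Delta\subset\Sp(H)$ be a subgroup that preserves a lattice. We denote by $\Nscr(\Delta)$ the set of nilpotent $A\in\Lie\Sp(H)$ such that $\exp(mA)\in\Delta$ for some integer $m\ge1$. It is stable under rational multiples and under conjugation by $\Delta$.

\begin{definition}
A \emph{block} of $\Delta$ is a nondegenerate subspace $H'\subseteq H$ of dimension at least $4$ such that $\Delta$ contains an arithmetic subgroup of $\Sp(H')$. Here $\Sp(H')$ acts trivially on $H'^{\perp}$.
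\end{definition}

For $\dim H\ge4$ we use the following theorems.
\begin{itemize}
\item[(G1)] An infinite normal subgroup of an arithmetic subgroup of $\Sp(H)$ has finite index (\cite{Ma}, Chapter~IV).
\item[(G2)] A finite-dimensional $\QQ$-representation of an arithmetic subgroup of $\Sp(H)$ agrees on a subgroup of finite index with an algebraic representation of $\Sp(H)$ (\cite{BMS}, Theorem~16.2).
\item[(G3)] Let $\Delta$ be Zariski dense. If $x\cdot x$ and $x\cdot y$ lie in $\Nscr(\Delta)$ for some linearly independent $x,y$ with $\langle x,y\rangle=0$, then $\Delta$ is arithmetic (\cite{Ve1}, Theorem~3.5; the two elements span the highest and the second highest root space).
\end{itemize}
By (G3), a Zariski dense group with a block is arithmetic. We also use that a Zariski dense subgroup of a unipotent $\QQ$-group is arithmetic if it preserves a lattice.

\subsection*{Families}

A \emph{family of dimension $g$} is a polarized abelian scheme $X\to S$ of relative dimension $g$ over a normal connected complex variety. Let $H$ be the first rational homology of a fiber, $\Delta\subset\Sp(H)$ the monodromy group, and $G$ the identity component of its Zariski closure.

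For a dominant morphism of normal connected varieties, the image of the map on fundamental groups has finite index. The same holds for a finite surjective map of normal connected analytic spaces. Hence $G$, $\nu(X)$ and the commensurability class of $\Delta$ do not change under dominant base change or isogeny. In particular, when convenient we may assume that $S$ is the normalization of an irreducible closed subvariety $V$ of the moduli space $\Ascr_{g,3}=\Gamma(3)\backslash\HH_g$ with level $3$ structure.

The group $G$ is semisimple and is normal in the generic Mumford--Tate group (\cite{De}, \cite{An}). The period map on the universal cover takes values in a single $G(\RR)$-orbit (\cite{Mo}, Section~3). In particular $\Delta$ is finite if and only if $\nu(X)=0$. Moreover $G=\Sp(H)$ if and only if $X$ is Hodge generic with $\nu(X)>0$. In this case we call $X$ \emph{full}. A full family is \emph{arithmetic} if $\Delta$ is arithmetic, and \emph{thin} otherwise. A family with $\nu(X)=d_g$ is arithmetic, because $S$ dominates the moduli space.

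After a finite \'etale base change, $\Delta$ is neat and contained in $G$. The isotypic components of the $G$-module $H$ are stable under the Mumford--Tate group. So they are mutually orthogonal and define a decomposition of $X$ up to isogeny. We call its factors the \emph{components} of $X$.

\begin{lemma}\label{NotFull}
Let $X$ be a family of dimension $h\ge2$ which has only one component and is not full. Then $\nu(X)\le h(h+2)/4$.
\end{lemma}

\begin{proof}
Let $\gfr:=\Lie G_\CC$, with its Hodge grading. Then $\nu(X)\le\dim\gfr^{-1,1}$. The grading is given by an element $\xi\in\gfr$, which has at most two eigenvalues on each irreducible summand of $H_\CC$. All these summands have the same dimension $\delta$. The image of $\gfr^{-1,1}$ in the endomorphisms of one summand has dimension at most $\delta^2/4$. If the summand is self-dual, the image consists of symmetric or of alternating matrices of size $\delta/2$, so its dimension is at most $\delta(\delta+2)/8$. The other summands occur in dual pairs, and dual representations have the same kernel. Therefore
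\[
\dim\gfr^{-1,1}\le\frac{2h}{\delta}\cdot\frac{\delta(\delta+2)}8=\frac{h(\delta+2)}4.
\]
This proves the claim if $H_\CC$ is reducible.

Let $H_\CC$ be irreducible. If $\gfr$ is not simple, then $H_\CC$ is a tensor product of self-dual representations of the simple factors, each of dimension at most $h$. As $\xi$ has only two eigenvalues, it lies in one factor. Hence $\dim\gfr^{-1,1}\le h(h+2)/8$.

If $\gfr$ is simple, Satake's classification \cite{Sat} leaves three cases: the middle exterior power in type $A_{2r-1}$ with $r\ge3$, the spin representation in type $B_r$ with $r\ge5$, and a half spin representation in type $D_r$ with $r\ge6$. In these cases $\dim\gfr^{-1,1}$ is $2r-1$, $2r-1$ and $2r-2$, respectively. This is at most $h\le h(h+2)/4$.
\end{proof}

\begin{lemma}\label{Kernel}
Let $X$ be isogenous to a product $X_1\times X_2$ of polarized families, and let $H=H_1\oplus H_2$ be the corresponding decomposition. If $\nu(X)>\nu(X_2)$, then the kernel of $\Delta\to\Sp(H_2)$ is infinite. If in addition $X_1$ is arithmetic of dimension at least $2$, then $H_1$ is a block of $\Delta$.
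\end{lemma}

\begin{proof}
There is a smooth curve mapping to $S$ over which $X_2$ is isotrivial and $X$ is not. Its monodromy is finite on $H_2$ and infinite on $H$. This shows the first assertion. The kernel embeds as a normal subgroup into the monodromy group of $X_1$, so the second assertion follows from (G1).
\end{proof}

\begin{lemma}\label{NoBlock}
Let $X_1,\dots,X_r$ be those components of $X$ that are arithmetic of dimension at least $2$, and let $X'$ be the product of the remaining components. If $\Delta$ has no block, then $\nu(X)=\nu(X')$.
\end{lemma}

\begin{proof}
Let $\Delta_i$ be the image and $K_i$ the kernel of the action of $\Delta$ on the homology $H_i$ of $X_i$. Let $K'$ be the kernel of the action on the homology of $X'$. Assume $\nu(X)>\nu(X')$. By Lemma~\ref{Kernel}, $K'$ has infinite image in some $\Delta_i$, say in $\Delta_1$.

For $j\ne1$ the image of $K_j$ in $\Delta_1$ is infinite as well. Otherwise it is trivial, by neatness, and we obtain a surjection $\Delta_j\to\Delta_1$. By (G2) this comes, up to finite index, from an isomorphism $\Sp(H_j)\to\Sp(H_1)$. Then $H_j\cong H_1$ as $G$-modules, which is false.

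Suppose that two normal subgroups of $\Delta$ have infinite image in $\Delta_1$. By (G1) both images have finite index. The intersection of the two subgroups contains their commutator, so it has infinite image too. It follows that $K'\cap K_2\cap\dots\cap K_r$ maps onto a subgroup of finite index of $\Delta_1$. Thus $H_1$ is a block, a contradiction.
\end{proof}

\section{Bruhat strata and decomposable fibers}\label{BRUHAT}

Let $D\subset H_\CC$ be an isotropic subspace of dimension $k$. It defines a flat subbundle over $\HH_g$, and the position of the Hodge filtration relative to $D$ stratifies $\HH_g$ in the manner of \cite{Wd}. We need only the closed Bruhat stratum, where the Hodge filtration contains $D$. If it is non-empty, it is a translate under $\Sp_{2g}(\RR)$ of
\[
\{\mathrm{point}\}\times\HH_{g-k}\subset\HH_k\times\HH_{g-k}\subset\HH_g.
\]

We use the Ax--Schanuel theorem (\cite{MPT}, Theorem~1.1) in the following form. Let $V\subseteq\Ascr_{g,3}$ and $E\subseteq\HH_g$ be irreducible algebraic subvarieties, and let $\tilde V\subseteq\HH_g$ be the inverse image of $V$. Then every irreducible component of $\tilde V\cap E$ of dimension greater than $\dim V+\dim E-d_g$ maps into a proper weakly special subvariety.

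\begin{proposition}\label{Split}
Let $S$ be the normalization of an irreducible closed subvariety $V\subseteq\Ascr_{g,3}$ of dimension $n$, and assume that the universal family $X\to S$ is full. Let $1\le k<g$ and $n\ge d_g-d_{g-k}$. Then there are a normal connected variety $S_1$ and a morphism $S_1\to S$ such that $X_{S_1}$ is isogenous to a product $Y\times Y'$ of polarized families, where $Y$ has dimension $k$ and
\[
\nu(Y)=d_k,\qquad \nu(X_{S_1})\ge n-k(g-k).
\]
\end{proposition}

\begin{proof}
Set $c:=d_g-d_{g-k}$. Write the points of $\HH_g$ as block matrices, and consider
\[
\Phi\colon\HH_g\to\HH_k\times\CC^{k(g-k)},\qquad \Omega\mapsto(\Omega_{11},\Omega_{12}).
\]
The target has dimension $c$. Choose a smooth point $z\in\tilde V$ with Mumford--Tate group $\GSp_{2g}$, and choose $\gamma_0\in\Sp_{2g}(\RR)$ with $\gamma_0z=iI_g$. The fiber $E$ of $\Phi\circ\gamma_0$ through $z$ is a closed Bruhat stratum. It is algebraic of codimension $c$. The adjoint group of $\GSp_{2g}$ is simple, so no proper weakly special subvariety of positive dimension passes through the image of $z$. As $n\ge c$, Ax--Schanuel shows that $\tilde V\cap E$ has dimension $n-c$ at $z$.

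Hence there is a small closed $c$-dimensional complex ball $B\subset\tilde V$ centered at $z$ with $B\cap E=\{z\}$. The holomorphic map $\Phi\circ\gamma_0|_B$ has positive degree over $(iI_k,0)$. The degree is stable under small perturbations. So for $\gamma\in\Sp_{2g}(\QQ)$ close to $\gamma_0$, the set $\Phi(\gamma B)$ contains a neighborhood of $(iI_k,0)$. Thus the image of $\gamma\tilde V\cap(\HH_k\times\HH_{g-k})$ in $\HH_k$ contains a non-empty open set.

For a suitable level $N$, the element $\gamma^{-1}$ induces a finite unramified morphism
\[
\Ascr_{k,N}\times\Ascr_{g-k,N}\to\Ascr_{g,3}.
\]
Its fiber product with $S$ has an irreducible component that dominates $\Ascr_{k,N}$, and every component has dimension at least $n-k(g-k)$. Let $S_1$ be the normalization of a dominating component.
\end{proof}

\begin{corollary}\label{AllGenera}
Let $g\ge4$. A full family of dimension $g$ with $\nu(X)>d_g-d_{\lfloor g/2\rfloor}$ is arithmetic.
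\end{corollary}

\begin{proof}
Apply Proposition~\ref{Split} with $k=\lfloor g/2\rfloor$. Then $Y$ is arithmetic and $\nu(X_{S_1})>d_{g-k}\ge\nu(Y')$. By Lemma~\ref{Kernel} the monodromy group over $S_1$ has a block. Hence $\Delta$ has one, and (G3) applies.
\end{proof}

\section{Monodromy at the boundary}\label{BOUNDARY}

Let $W\subset H$ be an isotropic subspace of dimension $\tau$ with $0<\tau<g$, and set $\bar H:=W^\perp/W$. Let $P\subset\Sp(H)$ be the subgroup fixing $W$ pointwise. There is an exact sequence
\[
1\to U\to P\to\Sp(\bar H)\to1,
\]
where $U$ is unipotent with Lie algebra $\ufr=W\cdot W^\perp$. We identify $\ufr/(W\cdot W)$ with $W\otimes\bar H$. For a subgroup $\Lambda\subset P(\QQ)$ preserving a lattice, let $\bar\Lambda$ be its image in $\Sp(\bar H)$. Let $\ufr_\Lambda$ be the Lie algebra of the Zariski closure of $\Lambda\cap U$, and let $\vfr_\Lambda$ be the image of $\ufr_\Lambda$ in $W\otimes\bar H$. Then
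\begin{equation}\label{InN}
\ufr_\Lambda\subseteq\Nscr(\Lambda).
\end{equation}

\begin{lemma}\label{LiftBlock}
If $\bar\Lambda$ has a block, then so has $\Lambda$.
\end{lemma}

\begin{proof}
Shrinking $\Lambda$, we may assume that $\bar\Lambda$ is an arithmetic subgroup of $\Sp(H')$ for a block $H'\subseteq\bar H$, and that the Zariski closure $Q$ of $\Lambda$ is connected. The Zariski closure $U'$ of $\Lambda\cap U$ is normal in $Q$, and $\bar\Lambda$ maps to $Q/U'$ with Zariski dense image. By (G2), $Q/U'$ is semisimple. Hence $Q\cap U=U'$ and $Q/U'=\Sp(H')$. Now $\Lambda\cap U'$ and $\bar\Lambda$ are both arithmetic, so $\Lambda$ is arithmetic in $Q$. It therefore contains an arithmetic subgroup of a Levi subgroup $L$ of $Q$ defined over $\QQ$.

Choose an $L$-stable complement $\tilde H$ of $W$ in $W^\perp$. The group $L$ acts trivially on $\tilde H^\perp$, which is an extension of the dual of $W$ by $W$. So $L$ is the symplectic group of the lift of $H'$ to $\tilde H$, and this lift is a block.
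\end{proof}

\begin{proposition}\label{Boundary}
Let $V\subseteq\Ascr_{g,3}$ be irreducible and closed of dimension $n$, and let $\Delta$ be the monodromy group over its normalization. Suppose that a point of $V$ over a discretely valued extension of $\CC$ has semistable reduction with toric rank $\tau$, $0<\tau<g$, and abelian part $B$. Then there are an isotropic subspace $W$ of dimension $\tau$, a subgroup $\Lambda\subseteq\Delta\cap P$, and a family $\bar X\to Z$ with homology $\bar H$, such that:
\begin{itemize}
\item[(1)] $B$ is geometrically isomorphic to the fiber of $\bar X$ over some scheme-theoretic point of $Z$.
\item[(2)] $\bar\Lambda$ has finite index in the monodromy group of $\bar X$.
\item[(3)] $n\le\nu(\bar X)+\frac12\dim\vfr_\Lambda+d_\tau$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\bar V$ be the closure of $V$ in a smooth toroidal compactification $\bar\Ascr$ of $\Ascr_{g,3}$. The center of the valuation lies in a boundary stratum $\Sigma$ of toric rank $\tau$. Let $c$ be the codimension of $\Sigma$, and let $W$ be a corresponding isotropic subspace. We recall the following from \cite{AMRT}, Chapter~III, and \cite{FC}, Chapter~IV.

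The stratum $\Sigma$ is a torsor under a torus of dimension $d_\tau-c$ over an abelian scheme $\Xscr\to\Ascr_{g-\tau,3}$. The fibers of $\Xscr$ have rational homology $W\otimes\bar H$, and the map $\Sigma\to\Ascr_{g-\tau,3}$ records the abelian part. Set $\Gamma_P:=\Gamma(3)\cap P$. There are a partial compactification $\Uscr$ of $\Gamma_P\backslash\HH_g$ and a local isomorphism $\rho\colon\Uscr\to\bar\Ascr$ which identifies the closed stratum of $\Uscr$ with $\Sigma$. The map $\Sigma\to\Xscr$ extends to $\Uscr$, and the induced map $\Gamma_P\to\pi_1(\Xscr)$ is the quotient by $\Gamma_P\cap\exp(W\cdot W)$.

Let $T$ be an irreducible component of $\bar V\cap\Sigma$ containing the center. Then $\dim T\ge n-c$. Let $R$ and $Z$ be the normalizations of the closures of the images of $T$ in $\Xscr$ and in $\Ascr_{g-\tau,3}$, respectively. Then
\begin{equation}\label{DimR}
\dim R\ge n-d_\tau.
\end{equation}
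The universal family $\bar X\to Z$ satisfies (1), and $\nu(\bar X)=\dim Z$. Let $\Pi$ be the image of $\pi_1(R)$ in $\pi_1(\Xscr)$.

Let $\Vscr$ be the normalization of an irreducible analytic component of $\rho^{-1}(\bar V)$ containing $T$. Let $\Vscr^\circ\subset\Vscr$ be the inverse image of the smooth locus of $V$. With a suitable choice of base points, the image $\Lambda_0$ of $\pi_1(\Vscr^\circ)$ in $\Gamma_P$ lies in $\Delta$. As $\Vscr$ is normal, $\pi_1(\Vscr^\circ)\to\pi_1(\Vscr)$ is surjective. Some irreducible closed analytic subspace of $\Vscr$ is finite and surjective over $T$, and the normalization of $T$ dominates $R$. Hence the image of $\Lambda_0$ in $\pi_1(\Xscr)$ contains a subgroup of finite index of $\Pi$. Let $\Lambda$ be the inverse image of $\Pi$ in $\Lambda_0$. As $R\to Z$ is dominant, (2) holds.

Let $F$ be the normalization of an irreducible component of a general fiber of $R\to Z$. It is finite over a fiber of $\Xscr$. The image of $H_1(F,\QQ)$ in $W\otimes\bar H$ is the homology of the abelian subvariety generated by the differences of points of $F$. This image lies in $\vfr_\Lambda$, so
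\[
\dim\vfr_\Lambda\ge2\dim F=2(\dim R-\dim Z).
\]
Together with \eqref{DimR} this gives (3).
\end{proof}

\section{The number of moduli of a thin family}\label{PROOF}

For $g\ge2$ let $t(g)$ be the largest number of moduli of a thin family of dimension $g$. We set $t(g):=0$ if there is no such family.

\begin{theorem}\label{Main}
There is an integer $g_0\ge2$ such that $t(g)\le(g^2+3)/4$ for all $g\ge g_0$.
\end{theorem}

We first explain what this gives for arbitrary families.

\begin{corollary}\label{General}
Let $X$ be a family of dimension $g\ge2g_0$ with $\nu(X)>g(g+2)/4$. Then $X$ has a component $X_1$ of dimension $h>g/2$ whose homology is a block of $\Delta$.
\end{corollary}

This implies Theorem~\ref{Intro2}. Indeed, $\Delta$ then has finite index in the product of its images in the symplectic groups of the block and of its orthogonal complement.

\begin{proof}
Let $X_1$ be a component of largest dimension $h$, and let $X'$ be the product of the others. Summing over the components gives $\nu(X)\le g(h+1)/2$, so $h>g/2\ge g_0$. With $s:=g-h$ we have
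\[
\frac{g(g+2)}4-d_s-\frac{h(h+2)}4=\frac{s(3h-g)}4\ge0.
\]
Hence $\nu(X_1)\ge\nu(X)-\nu(X')>h(h+2)/4$. By Lemma~\ref{NotFull}, $X_1$ is full. By Theorem~\ref{Main} it is arithmetic. Now apply Lemma~\ref{Kernel}.
\end{proof}

\begin{example}\label{Sharp}
Let $g$ be even and let $F$ be a real quadratic field. The Shimura variety of PEL type classifying abelian varieties of dimension $g$ with real multiplication by $F$ has dimension $2d_{g/2}=g(g+2)/4$. The group $G$ acts irreducibly on $H$ and commutes with $F$. So the conclusion of Corollary~\ref{General} fails.
\end{example}

The inductive step in the proof of Theorem~\ref{Main} is the following.

\begin{proposition}\label{Step}
Let $X$ be a thin family of dimension $g\ge600$, and let $n:=\nu(X)$. Let $\kappa$ be an integer with $g/4<\kappa\le g-2$ and $n\ge d_g-d_{g-\kappa-1}$. Then there are a family $\bar X$ of dimension $h_0+h_1<g$ whose monodromy group has no block, and a component $\bar X_1$ of $\bar X$ of dimension $h_1$, such that
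\begin{equation}\label{EqStep}
\nu(\bar X_1)\ge d_\kappa,\qquad n\le\nu(\bar X)-d_{h_0}+d_{g-h_1}.
\end{equation}
In particular $h_1\ge\kappa$.
\end{proposition}

\begin{proof}
We may assume that $S$ is the normalization of some $V\subseteq\Ascr_{g,3}$. Apply Proposition~\ref{Split} with $k=\kappa+1$. The function field of $S_1$ contains that of $\Ascr_{k,N}$. Extend to it the discrete valuation given by a boundary divisor of $\Ascr_{k,N}$ of toric rank one. At this valuation $X$ has semistable reduction, because of the level structure, and the toric rank $\tau$ is positive. The abelian part has the generic principally polarized abelian variety of dimension $\kappa$ as a geometric isogeny factor.

Let $W$, $\Lambda$ and $\bar X\to Z$ be given by Proposition~\ref{Boundary}, and let $\bar G$ be the connected monodromy group of $\bar X$. Pass to a finite \'etale cover of $Z$ over which the components of $\bar X$ are defined, and shrink $\Lambda$ accordingly. As $X$ is thin, Lemma~\ref{LiftBlock} and (G3) show that the monodromy group of $\bar X$ has no block.

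By Proposition~\ref{Boundary}~(1) there are a normal connected variety $Z_1$ and a morphism $Z_1\to Z$ such that $\bar X_{Z_1}$ has an isogeny factor $Y_1$ of dimension $\kappa$ with $\nu(Y_1)=d_\kappa$. The generic fiber of $Y_1$ is simple. Hence $Y_1$ is an isogeny factor of the pullback of a single component $\bar X_1$, and $\nu(\bar X_1)\ge d_\kappa$. Write $\bar H=H_0\oplus H_1$, where $H_1$ is the homology of $\bar X_1$ and $H_0$ is that of the other components. Set $h_i:=\frac12\dim H_i$. We claim that
\begin{equation}\label{Claim}
\vfr_\Lambda\subseteq W\otimes H_0.
\end{equation}
Granting this, Proposition~\ref{Boundary}~(3) gives $n\le\nu(\bar X)+h_0\tau+d_\tau$. As $h_0+\tau=g-h_1$, this is the second inequality of \eqref{EqStep}.

To prove \eqref{Claim}, write $H_1\cong M^m$ for an irreducible $\bar G$-module $M$. It is non-trivial because $\nu(\bar X_1)>0$. We need two facts about $M$.

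First, the homology of $Y_1$ is an absolutely irreducible representation of $\pi_1(Z_1)$ of dimension $2\kappa$ which embeds into $M$. Its homomorphisms to $M$ form a vector space over the division algebra $\End_{\bar G}(M)$. Its multiplicity in $H_1$ is therefore at least
\[
e:=m\dim_\QQ\End_{\bar G}(M)=\dim_\QQ\Hom_{\bar G}(M,H_1).
\]
Thus $\kappa e\le h_1<4\kappa$, and we obtain $m\le e\le3$.

Second, $Z_1$ dominates the moduli space of $Y_1$. Choose an irreducible curve in the Satake compactification of this moduli space through a general point and a zero-dimensional cusp, and a curve in $Z_1$ dominating it. At some puncture of the latter curve, $Y_1$ is totally degenerate. Let $N\in\Lie\bar G$ be the logarithm of a unipotent power of the local monodromy there. Then $N^2=0$, so $NH_1$ is isotropic. Moreover $\dim NH_1\ge\kappa$, so
\[
\dim NM\ge\kappa/3>50.
\]

Let $L$ be a Levi subgroup, defined over $\QQ$, of the identity component of the Zariski closure of $\Lambda$. It maps isomorphically onto $\bar G$. Identify $\bar H$ with an $L$-stable complement of $W$ in $W^\perp$. Then we have a decomposition of $L$-modules
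\[
\ufr=(W\cdot W)\oplus(W\cdot H_0)\oplus(W\cdot H_1),
\]
and the last summand is the $M$-isotypic part. The subspace $\ufr_\Lambda$ is $L$-stable. If \eqref{Claim} fails, $\ufr_\Lambda$ therefore contains the image of a non-zero equivariant map $M\to W\cdot H_1$. Such a map can be written as
\[
v\mapsto\sum_{i=1}^rw_i\cdot x_i(v),
\]
with linearly independent $w_i\in W$ and linearly independent $x_i\in\Hom_{\bar G}(M,H_1)$. In particular $r\le e\le3$. Every non-trivial $\QQ$-linear combination of the $x_i$ is injective, as $M$ is irreducible. The vectors $w_i$ and the spaces $x_i(NM)$ lie in the isotropic subspace $W\oplus NH_1$. By \eqref{InN} we may apply Lemma~\ref{SmallRank} below to the restrictions of the $x_i$ to $NM$. It shows that $\Delta$ is arithmetic, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Set $\varphi(1):=1$, and $\varphi(h):=\max\{t(h),h(h+2)/4\}$ for $h\ge2$. By Lemma~\ref{NotFull}, a component of dimension $h$ has at most $\varphi(h)$ moduli, unless it is arithmetic with $h\ge2$. In Proposition~\ref{Step} we are therefore in one of two cases.
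\begin{itemize}
\item[(A)] $\bar X_1$ is arithmetic. By Lemma~\ref{NoBlock}, $\nu(\bar X)$ is the number of moduli of a product of components of dimensions $a_1,a_2,\dots$ with $\sum a_i\le h_0$, each with at most $\varphi(a_i)$ moduli. In particular $d_\kappa\le\nu(\bar X)\le d_{h_0}$. Hence
\[
h_0\ge\kappa,\qquad n\le d_{g-\kappa},\qquad n\le d_{g-\kappa}-d_{h_0}+\sum\varphi(a_i).
\]
\item[(B)] $\bar X_1$ is not arithmetic. Then $d_\kappa\le\varphi(h_1)$ and $n\le\varphi(h_1)+d_{g-h_1}$. With $s:=g-h_1\ge1$ the last inequality reads
\begin{equation}\label{Recursion}
n-\frac{g^2}4\le\varphi(h_1)-\frac{h_1^2}4-\frac{s(3h_1-g-2)}4.
\end{equation}
\end{itemize}
From now on $g$ is sufficiently large and $n=t(g)$.

We first show that there is a constant $C$ such that
\begin{equation}\label{Crude}
\varphi(h)\le0.285\,h^2+C\qquad\text{for all }h.
\end{equation}
Suppose that $n>0.285\,g^2$. We may take $\kappa=\lceil0.34\,g\rceil$, because then
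\[
d_g-d_{g-\kappa-1}=0.2822\,g^2+O(g)\le n.
\]
Case (A) is impossible, as $d_{g-\kappa}=0.2178\,g^2+O(g)$. In case (B) we have $3h_1-g-2\ge0$, so \eqref{Recursion} gives $n\le\varphi(h_1)+(g^2-h_1^2)/4$. Thus \eqref{Crude} follows by induction, once $C$ is chosen to cover the finitely many small dimensions.

Now suppose only that $n>g^2/4$. We may take $\kappa=\lceil0.29\,g\rceil$, because then
\[
d_g-d_{g-\kappa-1}=0.24795\,g^2+O(g)\le n.
\]
In case (A), \eqref{Crude} gives $\sum\varphi(a_i)\le0.285\,h_0^2+Cg$. Hence
\[
n\le\bigl(0.25205-0.215\cdot0.29^2\bigr)g^2+O(g)<g^2/4,
\]
a contradiction. So we are in case (B). There $0.285\,h_1^2+C\ge d_\kappa\ge0.04205\,g^2$, which implies $h_1\ge0.38\,g$ and $3h_1-g-2\ge g/8$.

Set $\varepsilon(h):=t(h)-h^2/4$. If $\varphi(h_1)=t(h_1)$, then \eqref{Recursion} gives $\varepsilon(g)\le\varepsilon(h_1)-g/32$. Otherwise it gives
\[
\varepsilon(g)\le\frac{g-s}2-\frac{s(2g-3s-2)}4.
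\]
The right hand side is convex in $s$. It equals $3/4$ for $s=1$ and is negative for $s=0.62\,g$. Hence it is at most $3/4$. Altogether we have shown, for all large $g$, that
\[
\varepsilon(g)\le\max\Bigl\{\frac34,\ \max_{2\le h<g}\varepsilon(h)-\frac g{32}\Bigr\}.
\]
This implies that $\varepsilon$ is bounded above. The same inequality then gives $\varepsilon(g)\le3/4$ for all large $g$.
\end{proof}

\section{Unipotent elements of small rank}\label{UNIP}

It remains to supply the arithmeticity criterion used in the proof of Proposition~\ref{Step}. Let $\Delta\subset\Sp(H)$ be a Zariski dense subgroup preserving a lattice, and set $\Nscr:=\Nscr(\Delta)$. If $A,B\in\Nscr$ and $[A,B]$ commutes with $A$ and $B$, then $[A,B]\in\Nscr$. Indeed, $[A,B]$ is then nilpotent, and the commutator of $\exp(mA)$ and $\exp(mB)$ is $\exp(m^2[A,B])$.

\begin{lemma}\label{SmallRank}
Let $1\le r\le3$, let $w_1,\dots,w_r\in H$ be linearly independent, and let $x_1,\dots,x_r\colon M\to H$ be linear maps on a $\QQ$-vector space $M$ of dimension at least $50$. Assume the following.
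\begin{itemize}
\item[(a)] Every non-trivial $\QQ$-linear combination of the $x_i$ is injective.
\item[(b)] The $w_i$ and the $x_i(M)$ together span an isotropic subspace.
\item[(c)] $A(v):=\sum_iw_i\cdot x_i(v)$ lies in $\Nscr$ for all $v\in M$.
\end{itemize}
Then $\Delta$ is arithmetic.
\end{lemma}

\begin{proof}
For $\gamma',\gamma''\in\Delta$ we denote the translates of $w_i,x_i,A$ by $w_i',x_i',A'$ and by $w_i'',x_i'',A''$, respectively. A formula such as $x(v)\perp w'$ means that $\langle x_i(v),w'_j\rangle=0$ for all $i,j$. It imposes at most $9$ linear conditions on $v$.

\emph{Step 1.} By Zariski density we can choose $\gamma'$ such that the matrix $c_{ij}:=\langle w_i,w_j'\rangle$ is invertible. Suppose that
\begin{equation}\label{Orth}
x(v)\perp w',\qquad x'(v')\perp w,\qquad x(v)\perp x'(v').
\end{equation}
Then $A(v)$ and $A'(v')$ both annihilate all $x_i(v)$ and all $x_j'(v')$, and $A(v)w_j'=\sum_ic_{ij}x_i(v)$. By \eqref{Bracket},
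\[
B(v,v'):=[A(v),A'(v')]=\sum_{i,j}c_{ij}\,x_i(v)\cdot x_j'(v'),
\]
and this element commutes with $A(v)$ and $A'(v')$. Hence $B(v,v')\in\Nscr$. This step does not use the lower bound on $\dim M$.

\emph{Step 2.} Let $M'\subseteq M$ be the subspace of all $v'$ with $x'(v')\perp w$. Then $\dim M'\ge41$. We claim that for some $\gamma''\in\Delta$ the map
\begin{equation}\label{Onto}
M'\to\QQ^{r\times r},\qquad v'\mapsto\bigl(\langle x'_j(v'),w''_l\rangle\bigr)_{j,l}
\end{equation}
is surjective. This is a Zariski open condition on $\gamma''$, so it suffices to satisfy it in $\Sp(H)$.

Let $E$ be a Lagrangian containing all $x_j'(M)$. We construct linear forms $\lambda_1,\dots,\lambda_r$ on $E$ such that the $r^2$ forms $\lambda_l\circ x_j'$ are linearly independent on $M'$. Assume that $\lambda_1,\dots,\lambda_{l-1}$ have been found. The common kernel $M'_l\subseteq M'$ of the forms obtained so far has dimension at least $35$. Consider the pairs $(u,\lambda)$, with $u\in\mathbb{P}^{r-1}$ and $\lambda$ a linear form on $E$, such that $\sum_ju_jx_j'$ is injective on $M'_l$ and $\lambda$ annihilates the image of $M'_l$. They form a variety of dimension at most
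\[
r-1+\dim E-35<\dim E.
\]
So some rational form $\lambda_l$ occurs in no such pair. By (a), the forms $\lambda_l\circ x_j'$ for $1\le j\le r$ are linearly independent on $M'_l$. This completes the construction.

Now write $\lambda_l=\langle\ ,y_l\rangle$ with $y_l$ in a Lagrangian complement of $E$. The $y_l$ are linearly independent and pairwise orthogonal. By Witt's theorem some element of $\Sp(H)$ sends each $w_l$ to $y_l$. This proves the claim.

\emph{Step 3.} As \eqref{Onto} is surjective, we can fix $v'\in M'$ such that $\langle x_j'(v'),w_l''\rangle$ is $1$ for $j=l=1$ and $0$ otherwise. Fix $v''\ne0$ with $x''(v'')\perp x'(v')$. Let $v$ run through the subspace of $M$ on which $x(v)$ is orthogonal to $w'$, $x'(v')$, $w''$ and $x''(v'')$. This subspace has dimension at least $50-36\ge5$, and \eqref{Orth} holds on it. Set
\[
a(v):=\sum_ic_{i1}x_i(v),\qquad b:=x_1''(v'')\ne0.
\]
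The element $B(v,v')$ sends $w_1''$ to $a(v)$, and it annihilates the other $w_l''$ and all $x_l''(v'')$. Hence
\[
[B(v,v'),A''(v'')]=a(v)\cdot b.
\]
Both $B(v,v')$ and $A''(v'')$ annihilate $a(v)$ and $b$, so $a(v)\cdot b\in\Nscr$. By (a) the map $v\mapsto a(v)$ is injective. We have thus found an isotropic subspace $I\subset b^\perp$ with $\dim I\ge5$ and $b\cdot I\subseteq\Nscr$.

\emph{Step 4.} Choose $\delta',\delta''\in\Delta$ such that $\langle b,\delta'b\rangle$ and $\langle b,\delta''b\rangle$ are non-zero and the pairing between $\delta'I$ and $\delta''I$ is perfect. These are non-empty Zariski open conditions. Choose $x\in I$, $x\ne0$, orthogonal to $\delta'b$ and $\delta''b$. Let $I'\subseteq\delta'I$ and $I''\subseteq\delta''I$ be the subspaces of vectors orthogonal to $b$ and $x$. Step~1, applied with $r=1$ to $b\cdot I$, shows that $x\cdot y\in\Nscr$ for all $y\in I'\cup I''$.

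Both subspaces have codimension at most $2$, and $\dim I\ge5$. So there are $y'\in I'$ and $y''\in I''$ with $\langle y',y''\rangle=1$. Then
\[
[x\cdot y',x\cdot y'']=x\cdot x,
\]
and this element commutes with $x\cdot y'$ and $x\cdot y''$. Hence $x\cdot x\in\Nscr$. The vectors $x$ and $y'$ are orthogonal. They are linearly independent because $\langle x,y''\rangle=0\ne\langle y',y''\rangle$. By (G3), $\Delta$ is arithmetic.
\end{proof}

\begin{thebibliography}{GMST}

\bibitem[AC]{AC} N.~A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. \textbf{54} (1979), 318--327.

\bibitem[An]{An} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

\bibitem[AMRT]{AMRT} A.~Ash, D.~Mumford, M.~Rapoport, Y.-S.~Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge University Press, 2010.

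\bibitem[BMS]{BMS} H.~Bass, J.~Milnor, J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem[CO]{CO} C.-L.~Chai, F.~Oort, \emph{Monodromy and irreducibility of leaves}, Ann. of Math. \textbf{173} (2011), 1359--1396.

\bibitem[De]{De} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[DM]{DM} P.~Deligne, G.~D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

\bibitem[ES]{ES} S.~Eterovi\'c, T.~Scanlon, \emph{Likely intersections}, arXiv preprint, 2022.

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[GM]{GM} M.~Goresky, R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[GS]{GS} P.~Griffiths, W.~Schmid, \emph{Recent developments in Hodge theory: a discussion of techniques and results}, in: Discrete subgroups of Lie groups and applications to moduli, Oxford University Press, 1975, 31--127.

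\bibitem[GMST]{GMST} S.~Grushevsky, G.~Mondello, R.~Salvati Manni, J.~Tsimerman, \emph{Compact subvarieties of the moduli space of complex abelian varieties}, arXiv preprint, 2024.

\bibitem[KU]{KU} N.~Khelifa, D.~Urbanik, \emph{Existence and density of typical Hodge loci}, arXiv preprint, 2023.

\bibitem[Ma]{Ma} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[MPT]{MPT} N.~Mok, J.~Pila, J.~Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. \textbf{189} (2019), 945--978.

\bibitem[Mo]{Mo} B.~Moonen, \emph{Linearity properties of Shimura varieties I}, J. Algebraic Geom. \textbf{7} (1998), 539--567.

\bibitem[NR]{NR} T.~Napier, M.~Ramachandran, \emph{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. \textbf{11} (1998), 375--396.

\bibitem[No]{No} M.~V.~Nori, \emph{A nonarithmetic monodromy group}, C. R. Acad. Sci. Paris S\'er. I \textbf{302} (1986), 71--72.

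\bibitem[Oo]{Oo} F.~Oort, \emph{A stratification of a moduli space of abelian varieties}, in: Moduli of abelian varieties, Progr. Math. \textbf{195}, Birkh\"auser, 2001, 345--416.

\bibitem[Sar]{Sar} P.~Sarnak, \emph{Notes on thin matrix groups}, in: Thin groups and superstrong approximation, MSRI Publ. \textbf{61}, 2014, 343--362.

\bibitem[Sat]{Sat} I.~Satake, \emph{Holomorphic imbeddings of symmetric domains into a Siegel space}, Amer. J. Math. \textbf{87} (1965), 425--461.

\bibitem[SV]{SV} S.~Singh, T.~N.~Venkataramana, \emph{Arithmeticity of certain symplectic hypergeometric groups}, Duke Math. J. \textbf{163} (2014), 591--617.

\bibitem[Ve1]{Ve1} T.~N.~Venkataramana, \emph{Zariski dense subgroups of arithmetic groups}, J. Algebra \textbf{108} (1987), 325--339.

\bibitem[Ve2]{Ve2} T.~N.~Venkataramana, \emph{Monodromy of cyclic coverings of the projective line}, Invent. Math. \textbf{197} (2014), 1--45.

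\bibitem[Wd]{Wd} T.~Wedhorn, \emph{Bruhat strata for Shimura varieties of PEL type}, arXiv preprint, 2013.

\end{thebibliography}

\end{document}
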